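\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbf{C}}
\newcommand{\h}{\mathbf{H}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\LS}{\operatorname{\overline{lim}}}
\newcommand{\pin}{p_{\mathrm{in}}}
\newcommand{\pout}{p_{\mathrm{out}}}

\title[The minimal spanning tree is not conformally invariant]{The scaling limit of the minimal spanning tree\\ is not conformally invariant}
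\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the scaling limit of the planar minimal spanning tree is not conformally invariant, as conjectured by Garban, Pete, and Schramm. The result holds for every subsequential limit on $\Z^2$ and on the triangular lattice, both in the whole plane and with free or wired boundary conditions.

The obstruction is that the cost of crossing an annulus depends on how the crossing strands are linked. We exhibit two link patterns of ten strands which are exchanged by inversion and have different crossing exponents. The proof relinks the strands at a positive density of scales and uses only standard estimates for near-critical percolation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

The conformal loop ensembles ($\CLE_\kappa$) \cite{She09,SW12} describe the scaling limits of the interfaces of critical planar lattice models, with $\kappa=6$ corresponding to percolation \cite{CN06}. For $\kappa\in(4,8)$ the loops touch each other, and they can be relinked at the touching points, called \emph{pivotal points} \cite{MSW20}. Ambrosio, Miller, and Yuan \cite{AMY25} studied this operation systematically. They showed that the strands of a partially explored $\CLE_\kappa$ can be completed according to any link pattern with positive probability, and that at most scales around a point the strands are separated well enough to be relinked at bounded cost. Resampling arguments also underlie the proof that whole-plane $\CLE_\kappa$ is invariant under inversion \cite{GMQ21}.

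There is a classical way of relinking all the loops of critical percolation at once. Give the edges of a lattice independent uniform labels, and add them in increasing order, skipping those which would close a cycle. This is Kruskal's algorithm, and its output is the \emph{minimal spanning tree} (MST). The macroscopic connections are made at pivotal edges whose labels are close to the critical value. Aizenman, Burchard, Newman, and Wilson \cite{ABNW99} proved that the MST has subsequential scaling limits. Camia, Fontes, and Newman \cite{CFN06} proposed to construct the limit from $\CLE_6$ by marking its pivotal points. Garban, Pete, and Schramm \cite{GPS18a,GPS18b} proved that a version of the MST on the triangular lattice has a scaling limit, and that it is invariant under translations, rotations, and dilations.

The question of whether the limit is conformally invariant goes back to \cite{ABNW99}; see also \cite{Sch07}. Simulations of Wilson \cite{Wil04} indicate that it is not. This is conjectured in \cite{GPS18b}, together with the weaker statement that the limit differs from that of the uniform spanning tree. The heuristic reason is that a conformal map $\varphi$ rescales the near-critical labels by a power of $|\varphi'|$. The difficulty is that the tree does not display its labels, so one has to find a property of the tree alone which detects the rescaling. The closest rigorous results that we know of are those of Damron, Sapozhnikov, and V\'agv\"olgyi \cite{DSV09}, who used near-critical pivotal edges at many scales to distinguish invasion percolation from critical percolation.

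In this article we prove the conjecture. Following the point of view of \cite{AMY25}, we consider the strands which cross a long annulus together with their link pattern. In contrast to the picture for $\CLE_\kappa$, the link pattern of the strands of the MST turns out to affect the exponent of the crossing probability.

\subsection{Main results}

We treat two models simultaneously.
\begin{enumerate}[(a)]
\item On $\Z^2$, the edge labels $x_e$ are independent and uniform on $[-1/2,1/2]$.
\item On the triangular lattice, with one direction horizontal, the vertices have independent uniform labels in $[-1/2,1/2]$. The edge $uv$ has label $(x_u\vee x_v,x_u\wedge x_v)$, and edge labels are ordered lexicographically. When an edge label is compared with a real number, only its first coordinate is used. This is the model of \cite{GPS18b}.
\end{enumerate}

\subsubsection{Failure of conformal invariance}

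We call $D\subseteq\C$ \emph{admissible} if $D=\C$, or if $D$ is a Jordan domain in the Riemann sphere which agrees with the upper half-plane $\h$ near $0$. Examples are $\h$ and the square $(-1,1)\times(0,2)$.

\begin{definition}
Let $D$ be admissible and let the lattice have mesh $\varepsilon$. Give every edge which does not meet $D$ the label $+\infty$ (\emph{free} boundary conditions) or $-\infty$ (\emph{wired} boundary conditions). The MST $T=T_\varepsilon$ consists of the edges $e$ meeting $D$ whose endpoints are not joined by a path with all labels smaller than $x_e$. A \emph{tree path} is a simple path of $T$ contained in $D$.
\end{definition}

We view curves in the sphere modulo reparameterization, with the uniform distance. Let $\CT_\varepsilon$ be the closure of the set of tree paths. A \emph{scaling limit} of the MST is a weak limit of the laws of $\CT_{\varepsilon_k}$ along some sequence $\varepsilon_k\to0$, with respect to the Hausdorff distance between closed sets of curves. In the whole plane, this is the marginal of the limit considered in \cite{ABNW99,GPS18b} which records the subtrees with two leaves.

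\begin{theorem}\label{thm:main}
The following hold for both models.
\begin{enumerate}[(i)]
\item No scaling limit of the MST in $\C$ is invariant under all of the maps $z\mapsto-t/z$, $t>0$.
\item If $D\neq\C$ is admissible, then no scaling limit of the free or wired MST in $D$ is invariant under all conformal automorphisms of $D$.
\end{enumerate}
\end{theorem}

In particular, the MST does not have the same scaling limit as the uniform spanning tree, which is conformally invariant \cite{LSW04}. The M\"obius group is generated by the maps $z\mapsto az+b$ together with any one map which moves $\infty$. We therefore also obtain the following.

\begin{corollary}
A M\"obius transformation preserves the law of the whole-plane limit constructed in \cite{GPS18b} if and only if it fixes $\infty$.
\end{corollary}

\subsubsection{Link patterns and crossing exponents}

A \emph{crossing} of $A(r,R)=\{r\le|z|\le R\}$ is a path in this annulus which joins its two boundary circles. We number disjoint crossings counterclockwise. The numbering starts from the positive real axis if $D\ne\C$, and it may start anywhere if $D=\C$.

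\begin{definition}
A simple curve in $D$ is an \emph{inward serpentine} in $A(r,R)$ if it contains ten disjoint crossings which it traverses in the order
\begin{equation}\label{eq:in}
10,\ 9,\ 8,\ 1,\ 2,\ 7,\ 6,\ 3,\ 4,\ 5,
\end{equation}
alternately inwards and outwards, beginning inwards. An \emph{outward serpentine} is defined in the same way, beginning outwards and with the order
\begin{equation}\label{eq:out}
1,\ 2,\ 3,\ 10,\ 9,\ 4,\ 5,\ 8,\ 7,\ 6.
\end{equation}
\end{definition}

The map $z\mapsto-rR/z$ replaces the number $k$ by $11-k$, and so it exchanges the two notions. The links on the inner side of the annulus are
\begin{align*}
&\{4,5\},\ \{9,10\},\ \{1,8\},\ \{2,7\},\ \{3,6\} &&\text{for an inward serpentine,}\\
&\{4,5\},\ \{9,10\},\ \{2,3\},\ \{7,8\} &&\text{for an outward serpentine.}
\end{align*}
Fix the model, the domain, the boundary conditions, and a sequence $\varepsilon_k\to0$. Let
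\[
\pin(L)=\limsup_{r\to0}\,\limsup_{k\to\infty}\,\p[\text{some tree path of $T_{\varepsilon_k}$ is an inward serpentine in }A(r,Lr)],
\]
and define $\pout(L)$ in the same way using outward serpentines.

\begin{theorem}\label{thm:exponents}
There exist $\zeta<\infty$ and $c>0$ such that, as $L\to\infty$,
\[
\pin(L)\le L^{-\zeta+o(1)}\qquad\text{and}\qquad\pout(L)\ge L^{-\zeta+c}.
\]
\end{theorem}

Let us explain the mechanism. The labels which matter at distance $r$ from the origin lie in a window around $0$ whose width $w(r)$ decreases polynomially in $r$. As a result, two strands which are linked only far outside must belong to different critical clusters. Two neighboring strands which are linked near the origin have more freedom. Their labels up to distance $r$ are typically below $-cw(r)$, so a critical open path between them at distance $r$ need not belong to the tree. An inward serpentine has two such pairs of neighbors. An outward serpentine has the same two pairs and two more.

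We do not compute the cost of such a pair. Instead, we start from the strands of an inward serpentine, relink them at both ends, and insert open paths between strands $2$ and $3$ at an arbitrary subset of the good scales. Each subset produces an outward serpentine, and different subsets produce disjoint events. Counting arguments of this type go back to \cite{Kes63}; see also \cite{AG91,BN11}. Relinking at scales where the strands are separated follows the approach of \cite{AMY25}, although we work on the lattice and do not use the theorems of that paper.

\subsection*{Outline}

Section~\ref{sec:prelim} contains the percolation estimates that we need. In Section~\ref{sec:strands} we define the exponent and prove the upper bound for inward serpentines. In Section~\ref{sec:good} we show that many scales are suitable for relinking, even on the rare event that the strands exist. We carry out the relinking in Section~\ref{sec:relink} and deduce the main theorems in Section~\ref{sec:proofs}.

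\subsection*{Notation}

We write $B(z,r)$ for a ball and $A(z,r,R)=z+A(r,R)$. The notation $a\lesssim a'$ means $a\le Ca'$ for a constant $C$ which does not depend on the scale. Until Section~\ref{sec:proofs} the lattice has mesh $1$. Circles and balls stand for their lattice approximations, and we ignore rounding by a bounded number of lattice steps. When $D\neq\C$, a circuit around the origin means a half-circuit joining $\R_-$ to $\R_+$.

\section{Preliminaries}\label{sec:prelim}

We recall the minimax property of the MST in Section~\ref{subsec:minimax} and the standard near-critical estimates in Section~\ref{subsec:near}. In Section~\ref{subsec:four} we bound a four-arm event in which the near-critical edges may be given arbitrary states.

\subsection{The minimax property}\label{subsec:minimax}

\begin{lemma}\label{lem:minimax}
If $e$ is an edge of a tree path $P$, then no path with labels smaller than $x_e$ joins the two parts of $P\setminus\{e\}$. If a component of $\{f:x_f<\lambda\}$ is finite and contained in $D$, then any two of its vertices are joined by a tree path within that component.
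\end{lemma}

\begin{proof}
A path as in the first statement would form, with a part of $P$, a cycle whose largest label is on $P$. This contradicts the definition of $T$. The second statement follows by running Kruskal's algorithm in the component.
\end{proof}

\subsection{Near-critical percolation}\label{subsec:near}

We call the independent uniform labels (of the edges in model (a), of the vertices in model (b)) the \emph{basic variables}. A dual edge carries the label of the edge which it crosses. A path is \emph{open at level $\lambda$} if its labels are less than $\lambda$, and a dual path is \emph{closed at level $\lambda$} if its labels are at least $\lambda$. If no level is mentioned, it is $0$. This is bond or site percolation with parameter $1/2+\lambda$. In model (b), closed dual paths run alongside paths of closed sites.

Let $\pi_4(r,R)$ be the critical probability of four alternating arms across $A(r,R)$, and put
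\[
\pi_4(R)=\pi_4(1,R),\qquad w(R)=\frac{1}{R^2\pi_4(R)}.
\]
The following facts hold on both lattices; see \cite{Kes87,Nol08}, and \cite{vdBN21} for the upper bound in (P1).
\begin{enumerate}[(P1)]
\item We have $\pi_4(r,R)\asymp\pi_4(r,t)\pi_4(t,R)$ for $r\le t\le R$. For some $c>0$,
\[
(r/R)^{2-c}\lesssim\pi_4(r,R)\lesssim(r/R)^{1+c}.
\]
\item Fix $M$. Uniformly over the levels $|\lambda|\le Mw(R)$, the Russo--Seymour--Welsh (RSW) estimates hold up to scale $R$. The four-arm probabilities up to scale $R$ are comparable to $\pi_4$, also when the arms are required to land on prescribed macroscopic arcs. Three alternating arms cross $A(r,R)\cap\h$ with probability $\lesssim(r/R)^2$.
\item For $r\le R$, a given ball of radius $r$ meets a path of diameter $R$ which is open at level $-w(r)$ with probability $\lesssim e^{-cR/r}$. The same holds for dual paths which are closed at level $w(r)$.
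\end{enumerate}

By (P1) we can fix $b\ge100$ such that $w(bR)\le w(R)/2$ for all $R$. Given a large base radius $\rho$, we set
\[
\rho_i=b^i\rho,\qquad A_i=A(\rho_i,\rho_{i+1}),\qquad w_i=w(\rho_i),
\]
and we call $i$ a \emph{scale}. For a quantity $f$ depending on $\rho$, we write
\[
\LS f=\limsup_{r\to0}\,\limsup_{k\to\infty}f(r/\varepsilon_k).
\]
This is unchanged if $\rho$ is multiplied by a constant. The number of scales under consideration is always fixed when this limit is taken. We may thus assume that the rescaled domain agrees with $\C$ or $\h$ on all of these scales.

\subsection{Four arms with undetermined edges}\label{subsec:four}

For $W>0$, let $\CA_W(z,r,R)$ be the event that there is a set of edges $H$ with
\begin{equation}\label{eq:H}
\{e:x_e<-W\}\subseteq H\subseteq\{e:x_e\le W\}
\end{equation}
such that two different components of the restriction of $H$ to $A(z,r,R)$ cross this annulus. In the bulk, the next lemma is a form of the stability estimates of \cite{Kes87,DSV09,GPS18a}. We include a proof which covers both models and all boundary conditions.

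\begin{lemma}\label{lem:four}
Let $D\in\{\C,\h\}$ and fix $M$. For $z\in\overline D$, $1\le r\le R$, and $W\le Mw(R)$, we have $\p[\CA_W(z,r,R)]\lesssim\pi_4(r,R)$.
\end{lemma}

\begin{proof}
Consider first the smaller event in which $H=\{e:x_e\le W\}$. If $D=\C$, the bound is (P2). If $D=\h$, let $d$ be the point of $[r,R]$ closest to $\operatorname{Im}z$. There are four alternating arms from radius $r$ to $d$, and three alternating arms in a half-plane from radius $2d$ to $R/2$. Since $(d/R)^2\lesssim\pi_4(d,R)$, the bound follows again.

Now let $g(r,R)=\sup_z\p[\CA_W(z,r,R)]$, and let $H$ witness $\CA_W(z,r,R)$. Add to $H$, one at a time, the edges of $A(z,4r,R/4)$ with $|x_f|\le W$. If the two crossing components never merge, then the smaller event occurs in $A(z,4r,R/4)$. Otherwise, let $f$ be the edge which merges them, and let $t$ be its distance from $z$. The set obtained just before adding $f$ witnesses
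\[
\CA_W(z,r,t/2),\qquad\CA_W(f,2,t/4),\qquad\CA_W(z,2t,R).
\]
These three events and $\{|x_f|\le W\}$ are independent. Hence, for a constant $C_1$,
\[
g(r,R)\le C_1\pi_4(r,R)+C_1W\sum_{4r\le t\le R/4}t\,g(r,t/2)\,g(2,t/4)\,g(2t,R).
\]
If $g\le2C_1\pi_4$ for each factor in the sum, then by (P1) the second term is $\lesssim\pi_4(r,R)W/w(R)$. By induction on $R$, and downward induction on $r$ for fixed $R$, we get $g(r,R)\le2C_1\pi_4(r,R)$ whenever $W/w(R)$ is below a small constant. In general, (P1) shows that this condition holds once $R$ is divided by a constant depending on $M$. Doing so changes $\pi_4(r,R)$ by a bounded factor.
\end{proof}

We call an edge $e$ in $A_i$ \emph{important} if $\CA_{w_i}(e,2,\rho_i/10)$ occurs. Let $Y_i$ be the smallest integer $u\ge0$ such that no important edge in $A_i$ satisfies $|x_e|\le2^{-u}w_i$. It depends only on the labels in $A_{i-1}\cup A_i\cup A_{i+1}$. Whether $e$ is important is independent of $x_e$. Lemma~\ref{lem:four} and a union bound therefore give
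\begin{equation}\label{eq:Y}
\p[Y_i>u]\lesssim\rho_i^2\,\pi_4(\rho_i)\,2^{-u}w_i=2^{-u}.
\end{equation}

\section{Systems of strands}\label{sec:strands}

In this section we introduce an event which depends only on the labels in an annulus, and we show that it controls the probability of an inward serpentine. We say that $4$ and $5$ are \emph{partners}, and so are $9$ and $10$. The other indices have no partner.

\subsection{The crossing exponent}

\begin{definition}\label{def:E}
For $i<i'$, let $E_{i,i'}$ be the event that $A(\rho_i,\rho_{i'})$ has ten disjoint simple crossings $\gamma_1,\dots,\gamma_{10}$ in $D$, numbered counterclockwise and oriented outwards, with the following properties. All paths below are confined to the annulus; in the wired case they may use the edges outside $D$.
\begin{enumerate}[(E1)]
\item Each $\gamma_k$ is open.
\item If $k\ne l$ are not partners, then no open path joins $\gamma_k$ to $\gamma_l$.
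\item For each $k$ and each edge $e\in\gamma_k$, no path with labels smaller than $x_e$ joins the part of $\gamma_k$ after $e$ to the part before $e$ or to another crossing $\gamma_l$.
\end{enumerate}
We call the $\gamma_k$ \emph{strands}. If there are several choices, we pick one by a fixed rule.
\end{definition}

For $e\in\gamma_k$, let $H_e$ consist of the edges of the annulus with labels smaller than $x_e$, together with all edges of the strands other than $e$. We will use (E3) in the following form:
\begin{equation}\label{eq:He}
\text{the component of $H_e$ containing the part of $\gamma_k$ after $e$ meets the strands nowhere else.}
\end{equation}
By (E1), the set $H_e$ satisfies \eqref{eq:H} within the annulus whenever $x_e\ge-W$.

\begin{lemma}\label{lem:xi}
Let $q_n=\LS\p[E_{0,n}]$. There exists $\xi\in[0,\infty)$ such that $e^{-\xi n}\le q_n\le e^{-\xi n+o(n)}$.
\end{lemma}

\begin{proof}
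Properties (E1)--(E3) pass to crossings of a smaller annulus which are contained in the strands. By independence, $q_{m+n}\le q_mq_n$. By Fekete's lemma, it remains to show that $q_n\ge c^n$ for some $c>0$.

Fix $21$ disjoint sectors in $\h$. By RSW and the Harris inequality, with probability at least $c^n$ they contain crossings which are alternately closed and open, the first and last being closed. The ten open crossings then lie in different open clusters of the annulus, all contained in $D$. Choose $\gamma_k$ in the minimal spanning tree of the $k$th cluster. Then (E1) and (E2) hold, and (E3) follows from the minimax property in that cluster.
\end{proof}

\subsection{Inward serpentines}

\begin{proposition}\label{prop:upper}
We have $\pin(b^n)\le e^{-\xi n+o(n)}$.
\end{proposition}

\begin{proof}
Fix a small $\theta>0$, and let $m=\lfloor(1-\theta)n\rfloor$ and $W=w_m$. Let $N$ be the event that $A_{n-1}$ contains a circuit around the origin which is open at level $W$, and has no crossing in $D$ which is open at level $-W$. By (P3), $\LS\p[N^c]$ decays faster than exponentially in $n$.

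Suppose that $N$ occurs and that a tree path $P$ is an inward serpentine in $A(\rho_0,\rho_n)$. Let $\gamma_k$ be its $k$th crossing, oriented outwards and stopped on first reaching radius $\rho_{n-1}$. Each $\gamma_k$ is contained in a subpath of $P$ with both endpoints on the circuit. By Lemma~\ref{lem:minimax}, its labels are less than $W$. Let $H$ consist of the edges of the $\gamma_k$ and the edges of $A(\rho_0,\rho_{n-1})$ with labels less than $-W$. We claim that
\begin{equation}\label{eq:apart}
\text{$\gamma_k$ and $\gamma_l$ lie in different components of $H$ if $k\neq l$ are not partners.}
\end{equation}
Otherwise, by planarity, a path which is open at level $-W$ would join two \emph{neighboring} crossings which are not partners. In the order \eqref{eq:in}, the only neighbors which are linked on the inner side are the partners. The part of $P$ between these two crossings therefore crosses $A_{n-1}$, and so it has a label at least $-W$. This contradicts Lemma~\ref{lem:minimax}.

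Consider a block of scales $i,\dots,i+\ell-1$ in $[1,m]$, and suppose that no important edge in this block satisfies $|x_e|\le W$. We show that the $\gamma_k$ contain strands for $E_{i,i+\ell}$.
\begin{itemize}
\item Suppose that an edge $e\in\gamma_k$ in the block has $x_e\ge-W$. By Lemma~\ref{lem:minimax}, the two parts of $\gamma_k\setminus\{e\}$ are in different components of $\{f:x_f<x_e\}\cup(\gamma_k\setminus\{e\})$. Thus $e$ is important, which is excluded. This proves (E1).
\item Add to $H$, one at a time, the edges of the block with labels in $[-W,0)$. If \eqref{eq:apart} ever ceased to hold, the edge responsible would be important. This proves (E2).
\item For $\gamma_k$ itself and for its partner, (E3) follows from Lemma~\ref{lem:minimax}, since partners are linked on the inner side. For the other strands it follows from (E1) and (E2).
\end{itemize}

We can place at least $(1-2\theta)n/(\ell+2)-1$ blocks in $[1,(1-2\theta)n]$, with two unused scales between consecutive blocks. In each of them, either $E_{i,i+\ell}$ occurs or $Y_j>m-j\ge\theta n-1$ for one of its scales $j$. These events are independent for different blocks. By \eqref{eq:Y},
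\[
\pin(b^n)\le\LS\p[N^c]+\bigl(q_\ell+C\ell\,2^{-\theta n}\bigr)^{(1-2\theta)n/(\ell+2)-1}.
\]
The result follows from Lemma~\ref{lem:xi} on letting $n\to\infty$, then $\ell\to\infty$ and $\theta\to0$.
\end{proof}

\section{Separation of strands and good scales}\label{sec:good}

To relink the strands at a given scale, we need them to be separated there. To insert an open path between two of them, we also need their labels at smaller scales to be bounded away from $0$. We formulate these conditions in Section~\ref{subsec:gooddef}, and we show in Section~\ref{subsec:density} that they hold at many scales.

\subsection{Good and clean scales}\label{subsec:gooddef}

The \emph{cut circles} of scale $i$ are the circles of radii $10\rho_i$ and $30\rho_i$ about the origin. Let $M\ge1$ and $0<\delta_2\ll\delta_1\ll\delta_0<1$, and write $W_i=Mw_i$.

\begin{definition}
The scale $i$ is \emph{good} if the following hold.
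\begin{enumerate}[(G1)]
\item If $D\ne\C$, no open path in $D$ of diameter at least $\rho_i$ meets a cut circle within distance $\delta_0\rho_i$ of $\R$.
\item Every path in $D\cap A_i$ which is open at level $-W_i$ has diameter less than $\delta_0\rho_i/4$.
\item For every $z\in D$ on a cut circle, neither $\CA_{W_i}(z,\delta_1\rho_i,\rho_i)$ nor $\CA_{W_i}(z,\delta_2\rho_i,\delta_1\rho_i/3)$ occurs.
\end{enumerate}
\end{definition}

These conditions depend only on the labels in $A_i$. Choosing the parameters in the order $\delta_0,M,\delta_1,\delta_2$, we can make each of them as likely as we wish, for all large $\rho$. For (G1) this follows from RSW, and for (G2) from (P1) and (P3). For (G3), Lemma~\ref{lem:four} and a union bound over a net of the cut circles bound the two failure probabilities by constant multiples of $\delta_1^{c}$ and $\delta_2^{-1}(\delta_2/\delta_1)^{1+c}$. We fix the parameters so that a scale fails to be good with probability at most
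\[
p_0=(2e^{\xi+1})^{-8}.
\]

\begin{lemma}\label{lem:sep}
Suppose that $E_{0,n}$ occurs, that $i\in[1,n-2]$ is good, and that $z\in\gamma_k$ lies on a cut circle of scale $i$. Then no other strand meets $B(z,\delta_1\rho_i)$. Moreover, if $e\in\gamma_k$ and $x_e\ge-W_i$, then only one of the two parts of $\gamma_k\setminus\{e\}$ meets this ball.
\end{lemma}

\begin{proof}
Let $e\in\gamma_k$ with $x_e\ge-W_i$. By (G3), at most one component of $H_e$ crosses $A(z,\delta_1\rho_i,\rho_i)$. Both parts of $\gamma_k\setminus\{e\}$, and all other strands, leave $B(z,\rho_i)$. The second statement thus follows from \eqref{eq:He}. So does the first, since by (G2) we can choose such an edge $e$ before $z$.
\end{proof}

Let $u$ be an integer to be chosen below, and set $\eta=2^{-u}$. We call a scale $i\in[1,n-2]$ \emph{clean} if $Y_j\le u+i-j$ for all $1\le j\le i$.

\begin{lemma}\label{lem:clean}
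If $E_{0,n}$ occurs and $i$ is clean, then every edge of a strand in $A_1\cup\dots\cup A_i$ has label at most $-\eta w_i$.
\end{lemma}

\begin{proof}
Let $e$ be such an edge, in $A_j$. We may assume that $x_e\ge-w_j$. Then $e$ is important by \eqref{eq:He}. Since $x_e<0$, we get $x_e\le-2^{-u-(i-j)}w_j\le-\eta w_i$.
\end{proof}

\subsection{Density of good and clean scales}\label{subsec:density}

The bound \eqref{eq:Y} is too weak to be compared directly with the probability of $E_{0,n}$. We therefore keep track of the cost of the strands at all scales where $Y_j$ is not large.

\begin{proposition}\label{prop:density}
There exists $u$ such that the following holds for each $\theta\in(0,1/20)$ and all large $n$. There are scales $1\le i_-<\theta n$ and $(1-\theta)n<i_+\le n-2$ such that
\[
\LS\p\bigl[E_{0,n},\ i_-\text{ and }i_+\text{ are good, at least $n/4$ scales in $(i_-,i_+)$ are good and clean}\bigr]\ge\frac{e^{-\xi n}}{2n^2}.
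\]
\end{proposition}

\begin{proof}
\emph{Step 1: clean scales.} The number of scales in $[1,n-2]$ which are not clean is at most $\sum_{j=1}^{n-2}(Y_j-u)^+$. Let $Z$ be the part of this sum over one residue class modulo $3$. Then
\[
\E[2^{Z/2};E_{0,n}]\le\sum_J\E\Bigl[\prod_{j\in J}2^{(Y_j-u)/2}\mathbf 1_{Y_j>u};\,E_{0,n}\Bigr],
\]
where $J$ ranges over the subsets of the residue class. Removing the scales $j-1,j,j+1$ for $j\in J$ leaves at most $|J|+1$ intervals of scales, of total length $n-3|J|$. On $E_{0,n}$, the event of Definition~\ref{def:E} occurs in each of them. These events and the variables $(Y_j)_{j\in J}$ are independent. By Lemma~\ref{lem:xi} we have $q_m\le C_0e^{-(\xi-1/100)m}$ for all $m$. Together with \eqref{eq:Y}, this gives
\[
\LS\E[2^{Z/2};E_{0,n}]\le C_0e^{-(\xi-1/100)n}\bigl(1+CC_0e^{3\xi}2^{-u}\bigr)^n\le C_0e^{-(\xi-1/50)n}
\]
once $u$ is large enough. If at least $n/2$ scales are not clean, then $Z\ge n/6$ for one of the three classes. Since $(\log2)/12>1/50$, Markov's inequality shows that
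\[
\LS\p[E_{0,n},\ \text{at least $n/2$ scales are not clean}]=o(e^{-\xi n}).
\]

\emph{Step 2: good scales.} The probability that at least $n/8$ scales are not good is at most $2^np_0^{n/8}=e^{-(\xi+1)n}$. Further, by independence and Lemma~\ref{lem:xi},
\[
\LS\p[E_{0,n},\ \text{no scale in $[1,\theta n)$ is good}]\le p_0^{\theta n-2}\,q_{n-\lceil\theta n\rceil}=o(e^{-\xi n}),
\]
because $p_0\le e^{-\xi-1}$. The same argument applies to the scales in $((1-\theta)n,n-2]$.

Recall that $q_n\ge e^{-\xi n}$. Outside the exceptional events above, both end intervals contain a good scale, and at least $n/4$ scales in $[\theta n,(1-\theta)n]$ are good and clean. There are at most $n^2$ choices for $(i_-,i_+)$, and the result follows.
\end{proof}

\section{Relinking the strands}\label{sec:relink}

We now prove the lower bound for outward serpentines, in a form which is stable under passing to the scaling limit. Let $\CK(r,R)$ be the set of curves which contain ten crossings $\gamma_1,\dots,\gamma_{10}$ of $A(r,21R/20)$, traversed during disjoint time intervals in the order \eqref{eq:out}, alternately outwards and inwards and beginning outwards, such that
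\[
\gamma_k\cap\{|z|\ge19R/20\}\subseteq\{|\arg z-k\pi/11|\le1/100\}\qquad\text{for each }k.
\]
A tree path in $\CK(r,R)$ is an outward serpentine in $A(r,R)$.

\begin{proposition}\label{prop:lower}
There exists $c>0$ such that for all large $m$,
\[
\LS\p[\text{some tree path belongs to }\CK(\rho,b^m\rho)]\ge e^{-(\xi-c)m}.
\]
\end{proposition}

We describe the modification of the labels in Section~\ref{subsec:setup}, and we determine the resulting tree path in Section~\ref{subsec:tree}. In Section~\ref{subsec:count} we sum over all modifications. Constants may depend on $M,\delta_0,\delta_1,\delta_2,\eta$, but not on $n$ or $\theta$.

\subsection{Setup}\label{subsec:setup}

Fix $n$ and $i_\pm$ as in Proposition~\ref{prop:density}, and a set of scales $I\subseteq(i_-,i_+)$. Put $J=I\cup\{i_-,i_+\}$. Let $G_I$ be the event that $E_{0,n}$ occurs, all scales in $J$ are good, and all scales in $I$ are clean.

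Suppose that $G_I$ occurs. For consecutive elements $j<j'$ of $J$, consider the piece of $\gamma_k$ which ends on first reaching radius $10\rho_{j'}$ and starts at the last preceding visit to radius $30\rho_j$. We call these pieces \emph{segments} and their endpoints \emph{tips}. The segments of $\gamma_k$ occur along it in increasing order of scale. On each cut circle which carries tips, the ten tips are in counterclockwise order. They are $\delta_1\rho_j$-separated by Lemma~\ref{lem:sep}, and if $D\ne\C$ they are at distance at least $\delta_0\rho_j$ from $\R$ by (G1).

In the rest of this subsection, lengths at scale $j$ are measured in units of $\rho_j$. We approximate each tip by a \emph{marked point} from a fixed $(\delta_2/100)$-net of its cut circle. The marked points of a given scale have a bounded number of possible positions.

\subsubsection*{Figures}
For each possibility, we fix a \emph{figure} in $D\cap A(10,30)$. It consists of disjoint smooth arcs, which end at marked points and do not otherwise meet the cut circles. Each end is surrounded by a \emph{ball} of radius $\delta_2/2$, within which the figure is a radial line. Let $\sigma_k$ be the radial line across $A(19,21)$ at angle $k\pi/11$.
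\begin{itemize}
\item For $j=i_-$, there are four arcs in $\{|z|>12\}$. They link the marked points on the outer cut circle according to $\{2,3\},\{4,5\},\{7,8\},\{9,10\}$.
\item For $j=i_+$, there are five arcs in $\{|z|<28\}$. They link the marked points on the inner cut circle according to $\{1,2\},\{3,10\},\{4,9\},\{5,8\},\{6,7\}$. Within $\{|z|\le21\}$ they form ten \emph{legs}. The $k$th leg starts at the $k$th marked point and meets $A(19,21)$ in $\sigma_k$.
\item For $j\in I$, there are ten arcs. The $k$th arc joins the two marked points of $\gamma_k$ and meets $A(19,21)$ in $\sigma_k$. We add to the figure the \emph{rung}, which is the straight line between the midpoints of $\sigma_2$ and $\sigma_3$.
\end{itemize}
The links at $i_-$ and $i_+$ are planar, and they join the strands in the order \eqref{eq:out}. Fix $s>0$ which is much smaller than $\delta_2$ and than all distances and radii of curvature which occur in these finitely many figures.

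\subsubsection*{Realizing a figure}
Let $F_j$ be the event that the following hold.
\begin{enumerate}[(F1)]
\item For each arc there is a connected set of edges with labels less than $-W_j$, each within distance $s$ of the arc or within distance $\delta_2/10$ of one of its ends. This set contains a circuit around each end, at distance at least $\delta_2/20$ from that end.
\item Each component of the figure is flanked, from ball to ball, by closed dual paths which follow its contour at distance between $2s$ and $3s$. They stay at distance at least $\delta_2/4$ from the ends of the arcs. We call them \emph{walls}.
\item If $j=i_-$ (resp.\ $j=i_+$), there is a closed dual circuit around the origin within distance $s$ of the circle of radius $11$ (resp.\ $29$).
\item If $j\in I$, let $R_1$ be the rectangle of width $s$ along the rung which extends $3s/2$ beyond both of its ends. Let $R_2$ be the perpendicular rectangle of width $s$ and length $7s$ centered at the midpoint of the rung. Then $R_1$ is crossed lengthwise by an open path, and $R_2$ is crossed lengthwise by a dual path which is closed at level $-\eta w_j$. We call the latter the \emph{crossbar}.
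\end{enumerate}
Let $S_j=R_1\cap R_2$ if $j\in I$, and $S_j=\varnothing$ otherwise. Let $O_j$ be the region in which primal paths are required above, and $C_j$ the region in which dual paths are required, with $S_j$ removed from both. These three regions are disjoint, and $C_j\cup S_j$ lies strictly between the cut circles. The event $F_j$ depends only on the basic variables in $O_j\cup C_j\cup S_j$. It is decreasing in those of $O_j$ and increasing in those of $C_j$.

\begin{lemma}\label{lem:F}
For all large $\rho$, the probability of $F_j$ is bounded below by a positive constant.
\end{lemma}

\begin{proof}
For (F1)--(F3) this follows from (P2) and the Harris inequality. For (F4), let $v$ be a basic variable located in the middle third of the square $S_j$. Consider the event that its value $\lambda$ lies in $(-\eta w_j,0)$ and that, at level $\lambda$, it has two open arms in $R_1$ and two closed arms in $R_2$ reaching the respective short sides. By (P2), this has probability $\gtrsim\eta w_j\pi_4(\rho_j)$. It implies (F4). It also implies that $\lambda$ is the level at which $R_1$ becomes crossed, so the events for different $v$ are disjoint. Summing over $v$ shows that (F4) has probability $\gtrsim\eta$. We combine the four conditions using the Harris inequality, conditionally on the variables in $S_j$.
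\end{proof}

Let $O$, $C$, $S$ be the unions of these regions over $j\in J$. We say that a configuration of labels $x$ is a \emph{modification} of a configuration $y$ if their basic variables satisfy
\[
x\le y\text{ on }O,\qquad x\ge y\text{ on }C,\qquad x=y\text{ outside }O\cup C\cup S.
\]
Choose the most likely positions of the marked points on $G_I$. Let $G_I'\subseteq G_I$ be the event that they take these positions, and use the corresponding figures. Let $G_I''$ be the set of all modifications of configurations in $G_I'$, and put
\[
X_I=G_I''\cap\bigcap_{j\in J}F_j.
\]

\begin{lemma}\label{lem:cost}
There exists $c_1>0$ such that $\p[X_I]\ge c_1^{|I|+2}\,\p[G_I]$ for all large $\rho$.
\end{lemma}

\begin{proof}
Both $G_I''$ and $F=\bigcap_jF_j$ are decreasing on $O$ and increasing on $C$. By the Harris inequality, they are positively correlated given the variables outside $O\cup C$. The conditional probability of $F$ depends only on the variables in $S$, and that of $G_I''$ does not depend on these. Hence $\p[X_I]\ge\p[G_I'']\,\p[F]\ge\p[G_I']\prod_j\p[F_j]$. We conclude using Lemma~\ref{lem:F} and the bound on the number of positions of the marked points.
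\end{proof}

\subsection{The modified tree}\label{subsec:tree}

Let $x\in X_I$ be a modification of $y\in G_I'$. The strands, the sets $H_e$, and the properties of good and clean scales refer to $y$. The events $F_j$ and the tree $T$ refer to $x$.

Consider a segment between scales $j<j'$. Its \emph{core} is the part from its first edge with $y_e\ge-W_j$ to its last edge with $y_e\ge-W_{j'}$, inclusive. We call these two edges the \emph{end edges} of the core, at scales $j$ and $j'$ respectively. By (G2), the two discarded parts stay within distance $\delta_0\rho_j/4$ and $\delta_0\rho_{j'}/4$ of the respective tips. By Lemma~\ref{lem:sep}, the cores avoid all balls. Thus $x=y$ on the cores, while $x\le y$ on the discarded parts.

Suppose that the tips of two cores are joined by an arc of the figure at scale $j$. The discarded parts meet the circuits in (F1). The two cores are therefore joined by a path with $x$-labels less than $-W_j$, which we call a \emph{connector}. The cores and connectors together form a walk $P$ which runs along the strands in the order \eqref{eq:out}.

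Each component of a figure lies in a \emph{chamber}, which consists of the vertices in its balls and of those enclosed by its balls and walls. If the component contains a rung, then the crossbar divides it in two, and we regard the halves as separate chambers. In this way chambers correspond to connectors. We record two consequences of the construction.
\begin{itemize}
\item An $x$-open edge which leaves a chamber either has an endpoint in one of its balls or crosses a crossbar.
\item We have $x_e\ge y_e$ unless both endpoints of $e$ lie in the chambers of a single component of a figure.
\end{itemize}
We call the chambers and the vertices of the cores \emph{stations}. The stations are ordered along $P$.

A \emph{passage} is an $x$-open path whose endpoints are core vertices or lie in balls, which has no edge inside a chamber or across a crossbar, and whose other vertices are in no station. Along a passage we have $y\le x$. By (F3), we may assume that passages stay in $A(\rho_0,\rho_n)$. (In the wired case, reroute the part between the first and last visits to the boundary through the lower half-annulus.) The \emph{anchor} of an endpoint of a passage is the endpoint itself if it is a core vertex, and otherwise it is the tip in the same ball.

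If $a,a'$ are on the same strand, let $\gamma[a,a']$ be the part of the strand between them. If they are on partner strands, let $\gamma[a,a']$ consist of the first strand from $a$ back to its start, followed by the second strand from its start to $a'$.

\begin{lemma}\label{lem:passage}
The anchors $a,a'$ of a passage $Q$ lie on the same strand or on partner strands. If $\gamma[a,a']$ contains a core edge $e$, then some edge of $Q$ has $x$-label at least $x_e$.
\end{lemma}

\begin{proof}
We may assume that $a\ne a'$. Let $H$ be either the set of $y$-open edges of $A(\rho_0,\rho_n)$, or a set $H_f$ such that $y_f\ge-W_j$ whenever $a$ or $a'$ is a tip of scale $j$. We claim that if $Q\subseteq H$, then $a$ and $a'$ belong to the component of $H$ containing $Q$. This is clear for an anchor which is a core vertex. Suppose that $a$ is a tip of scale $j$. The other endpoint of $Q$ is in another ball or on a strand. In either case, the component containing $Q$ crosses $A(a,\delta_2\rho_j,\delta_1\rho_j/3)$. So does the component containing $a$. By (G3), the two components coincide, which proves the claim.

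Applying the claim to the set of $y$-open edges and using (E2), we get the first statement. For the second, let $f$ be the edge of $\gamma[a,a']$ with the largest $y$-label. Then $y_f\ge y_e=x_e$. If $a$ is a tip of scale $j$, then the first core edge met along $\gamma[a,a']$ from $a$ is an end edge at scale $j$, so that $y_f\ge-W_j$. The same applies to $a'$. If all $x$-labels on $Q$ were less than $x_e$, we would have $Q\subseteq H_f$. By the claim, $a$ and $a'$ would be connected in $H_f$, contradicting \eqref{eq:He}.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $e$ be a core edge. No path with $x$-labels less than $x_e$ joins a station before $e$ to a station after $e$. In particular, $e\in T$.
\end{lemma}

\begin{proof}
Such a path would be open. Consider two consecutive visits of it to stations on opposite sides of $e$. Between these visits, it is either a passage or a single edge across a crossbar.

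In the first case, the anchors $a,a'$ are on the same strand or on partners. The walk $P$ traverses the cores of a strand consecutively, and it passes from a strand to its partner at scale $i_-$. Hence $e\in\gamma[a,a']$, and we obtain a contradiction with Lemma~\ref{lem:passage}.

In the second case, let $j\in I$ be the scale of the crossbar. The part of $P$ between the two chambers runs inwards along $\gamma_2$ and back along $\gamma_3$. Thus $e$ lies in $A_1\cup\dots\cup A_j$. Lemma~\ref{lem:clean} gives $x_e\le-\eta w_j$, whereas an edge across the crossbar has label at least $-\eta w_j$. This is again a contradiction.
\end{proof}

\begin{lemma}\label{lem:serp}
On $X_I$, some tree path belongs to $\CK(\rho_{i_-+1},20\rho_{i_+})$.
\end{lemma}

\begin{proof}
Consider a connector at scale $j$, with endpoints $v,v'$, and its component in $\{e:x_e<-W_j\}$. Outside the chambers we have $x\ge y$. By (G2), this component is therefore contained in the union of the chambers of scale $j$ and the $(\delta_0\rho_j/2)$-neighborhoods of the tips of scale $j$. It is thus finite, and it lies in $D$ by (G1). By Lemma~\ref{lem:minimax}, it contains a tree path $\tau$ from $v$ to $v'$.

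Replace every connector of $P$ by this tree path. By Lemma~\ref{lem:cut} we obtain a walk $P'$ in $T$. It never backtracks, since the end edges adjacent to $\tau$ have labels at least $-W_j$. As $T$ has no cycles, $P'$ is a tree path.

It remains to examine $\tau$ when $j=i_+$. Suppose that it joins a core of $\gamma_k$ to a core of $\gamma_l$. By Lemma~\ref{lem:cut} applied to the two adjacent end edges, $\tau$ visits no station other than $v$, $v'$, and the chamber between them. The indices $k,l$ are not partners. By Lemma~\ref{lem:passage}, no passage leads from $v$ or the ball of $\gamma_k$ to $v'$ or the ball of $\gamma_l$. Hence $\tau$ passes from leg $k$ to leg $l$ within the chamber, and in doing so it goes beyond radius $21\rho_j$. Until it first reaches this radius, it meets $A(19\rho_j,21\rho_j)$ only along leg $k$. After its last visit to this radius, it does so only along leg $l$.

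The remaining parts of $P'$ lie within radius $10\rho_{i_+}$, and the first core of each strand starts in $A_{i_-}$. Therefore $P'$ contains the ten required crossings.
\end{proof}

\subsection{Summing over the modifications}\label{subsec:count}

\begin{lemma}\label{lem:disjoint}
The events $X_I$ for $I\subseteq(i_-,i_+)$ are pairwise disjoint.
\end{lemma}

\begin{proof}
Suppose that $x\in X_I\cap X_{I'}$ with $I\ne I'$. Let $i$ be the largest scale which belongs to exactly one of the two sets, say to $I$. The construction for $I$ provides an open path $Q$ as follows. It starts within distance $s\rho_{i_+}$ of the midpoint of $\sigma_2$ at scale $i_+$. It runs inwards along the cores and connectors of $\gamma_2$, crosses the rung of scale $i$, and returns along those of $\gamma_3$. It ends within distance $s\rho_{i_+}$ of the midpoint of $\sigma_3$. This path stays in $\{\rho_i<|z|<21\rho_{i_+}\}$, and it avoids the rectangles $R_2$ at all scales of $I$ larger than $i$.

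Now follow $Q$ through the stations of the construction for $I'$. The lines $\sigma_k$ and the rectangles $R_2$ do not depend on the marked points, and $I$ and $I'$ agree above $i$. Thus $Q$ starts in leg $2$ of a chamber, ends in leg $3$ of a chamber, and crosses no crossbar. It does not reach scale $i_-$, and it cannot change legs within a chamber of scale $i_+$. Each core vertex, leg, or other chamber which it visits belongs to a single strand. It must therefore contain a passage with one anchor on $\gamma_2$ and the other on a different strand. Since $2$ has no partner, this contradicts Lemma~\ref{lem:passage}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $V$ be the number of scales in $(i_-,i_+)$ which are good and clean. By Lemmas~\ref{lem:serp}, \ref{lem:disjoint}, and~\ref{lem:cost}, the probability that some tree path belongs to $\CK(\rho_{i_-+1},20\rho_{i_+})$ is at least
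\[
\sum_I\p[X_I]\ge c_1^2\sum_Ic_1^{|I|}\,\p[G_I]=c_1^2\,\E\bigl[(1+c_1)^V;G_\varnothing\bigr].
\]
Let $m=\lfloor(1-2\theta)n\rfloor-1$, so that $m\le i_+-i_--1$. The set $\CK(r,R)$ increases with $r$, and $\LS$ is invariant under dilations. Proposition~\ref{prop:density} therefore gives
\[
\LS\p[\text{some tree path belongs to }\CK(\rho,b^m\rho)]\ge\frac{c_1^2}{2n^2}\,(1+c_1)^{n/4}e^{-\xi n}.
\]
Since $c_1$ does not depend on $\theta$, we can choose $\theta$ so that $2\theta\xi<\frac18\log(1+c_1)$. The right side is then at least $e^{-(\xi-c)m}$ for some $c>0$ and all large $n$. Every large $m$ arises from some $n$, which completes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:exponents}]
Both $\pin$ and $\pout$ are non-increasing in $L$. The theorem thus follows from Propositions~\ref{prop:upper} and~\ref{prop:lower}, with $\zeta=\xi/\log b$.
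\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the laws of $\CT_{\varepsilon_k}$ converge to $\mu$, and that $\mu$ has the invariance in the statement. Fix $L=b^m$. If $D=\C$, let $\varphi_r(z)=-Lr^2/z$. Otherwise, let $\psi\colon D\to\h$ be conformal with $\psi(0)=0$. It is analytic at $0$ by Schwarz reflection, and we normalize it by $\psi'(0)=1$. We then put
\[
\varphi_r(z)=\psi^{-1}\bigl(-Lr^2/\psi(z)\bigr).
\]
In both cases $\varphi_r$ preserves $\mu$ and is a homeomorphism of the closure of $D$ in the sphere. As $r\to0$, the maps $z\mapsto\varphi_r(rz)/r$ converge to $z\mapsto-L/z$, uniformly on each fixed annulus.

Let $\CK=\CK(r,Lr)$. For each small $r$ there exists $\delta>0$ such that every simple curve in $D$ within distance $\delta$ of $\varphi_r(\CK)$ is an inward serpentine in $A(r,Lr/2)$. Indeed, its subarc corresponding to $\gamma_k$ contains a crossing of this annulus, with the opposite radial direction. The inner endpoint of this crossing has argument within $1/50$ of $(11-k)\pi/11$. The order \eqref{eq:out} thus becomes the order \eqref{eq:in}.

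The set $\{\CT:\dist(\CT,\CK)=0\}$ is closed, and $\varphi_r$ maps it into the open set $\{\CT:\dist(\CT,\varphi_r(\CK))<\delta\}$. Here $\dist$ is the infimum of the distances between the curves of the two sets. By the portmanteau theorem and the invariance of $\mu$,
\begin{align*}
\limsup_{k\to\infty}\p[\text{some tree path of $T_{\varepsilon_k}$ belongs to }\CK]
&\le\mu[\dist(\CT,\CK)=0]\\
&\le\mu[\dist(\CT,\varphi_r(\CK))<\delta]\\
&\le\liminf_{k\to\infty}\p[\dist(\CT_{\varepsilon_k},\varphi_r(\CK))<\delta].
\end{align*}
On the last event, some tree path is an inward serpentine in $A(r,Lr/2)$. Letting $r\to0$ and applying Propositions~\ref{prop:lower} and~\ref{prop:upper}, we obtain
\[
e^{-(\xi-c)m}\le\pin(b^m/2)\le\pin(b^{m-1})\le e^{-\xi m+o(m)}.
\]
This is false for large $m$.
\end{proof}

\end{document}
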